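\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\g{{\bf g}}\def\D{{\bf D}}\def\R{{\bf R}}\def\J{{\bf J}}
\def\MM{{\mathcal M}}\def\NN{{\mathcal N}}\def\HH{{\mathcal H}}
\def\JJ{{\mathcal J}}\def\DD{{\mathcal D}}\def\FF{{\mathcal F}}
\def\KK{{\mathcal K}}\def\RRR{{\mathbb R}}
\def\Si{\Sigma}\def\ep{\varepsilon}\def\de{\delta}\def\ga{\gamma}
\def\la{\lambda}\def\si{\sigma}\def\pr{\partial}\def\les{\lesssim}
\def\Lb{\underline L}\def\chib{\underline\chi}
\def\gd{g\mkern-8mu/}\def\Nd{\nabla\mkern-13mu/\,}
\def\ul{{\rm ul}}\def\Tt{\widetilde T}\def\ttt{\tilde t}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Div}{div}

\begin{document}
\title[The characteristic bounded $L^2$ curvature theorem]{The characteristic
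Cauchy problem of general relativity with bounded $L^2$ curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a bounded $L^2$ curvature theorem for vacuum data on two transversal
null hypersurfaces. The time of existence is bounded below in terms of the
curvature flux and of low regularity norms on the surface of intersection. The
data may be large and the surface may have any topology. The same proof treats
large spacelike-characteristic data, without maximality of the spacelike part
and without assumptions on a foliation of the null part. Previously, Czimek and
Graf had treated small perturbations of a maximal ball and its outgoing cone in
Minkowski space.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Einstein vacuum equations and the Cauchy problem}
A vacuum spacetime is a time-oriented Lorentzian $4$-manifold $(\MM,\g)$ with
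$\mathbf{Ric}=0$. It is determined by the first and second fundamental forms
$(g,k)$ of a spacelike Cauchy hypersurface, which is called maximal if
$\tr k=0$. Data can also be posed on two transversal null hypersurfaces (the
\emph{characteristic} problem), or on a compact spacelike hypersurface and the
outgoing null hypersurface of its boundary (the \emph{spacelike-characteristic}
problem). All data in this paper are smooth. Low regularity refers to the norms
on which the size of the development depends.

\subsection{The bounded $L^2$ curvature theorem and null hypersurfaces}
Klainerman, Rodnianski and Szeftel \cite{KRS,Sz} proved that the time of
existence for asymptotically flat maximal data is controlled by the $L^2$ norms
of $\mathrm{Ric}$ and $\nabla k$ and by the volume radius. Czimek
\cite{Cz1,Cz2} localised this to compact maximal data. Chen and Wu \cite{CW}
constructed maximal foliations from non-maximal data, under a smallness
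condition on the mean curvature that involves higher derivatives.

The study of gravitational collapse, beginning with Christodoulou's work on
weak cosmic censorship \cite{Chr}, calls for such theorems on null
hypersurfaces. The existence results for the characteristic problem in
\cite{Re,Luk,CCW} need derivatives of the curvature. Those of Luk and
Rodnianski \cite{LR} allow a singular curvature component, but need angular
derivatives of the others.

The closest earlier result is due to Czimek and Graf \cite{CG}. They consider a
maximal ball $\Si$ on which $\mathrm{Ric}$, $k$ and $\nabla k$ are small in
$L^2$. The outgoing null hypersurface has small curvature flux, and its
canonical foliation \cite{CG2} is close to that of a Minkowskian cone. They
obtain a maximal foliation for a unit time, and they propose the case of two
null hypersurfaces for future study. Large data cannot be reduced to their
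theorem by scaling, because a magnified surface looks like a plane and not like
a round sphere.

\subsection{The characteristic Cauchy problem for large data}
We first state our result informally. The precise statement is
Theorem~\ref{main}.

\begin{theorem}[Main theorem, version 1]
Consider vacuum data of arbitrary size, posed either
\begin{enumerate}
\item[(I)] on two null hypersurfaces meeting transversally in a closed surface
$S$, or
\item[(II)] on a compact spacelike hypersurface $\Si$, not necessarily maximal,
and on the outgoing null hypersurface of $S=\pr\Si$.
\end{enumerate}
Let the null hypersurfaces be regular for a unit affine length. Then the time
of existence is bounded below in terms of their $L^2$ curvature flux, an upper
bound for their expansions on $S$, and low regularity norms of the data on $S$
in case {\rm(I)}, or the $H^2\times H^1$ norm of $(g,k)$ in case {\rm(II)}.
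\end{theorem}

\emph{Remarks.}
\begin{enumerate}
\item Case (I) answers the question raised in \cite{CG}. Case (II) removes from
the spacelike-characteristic problem the smallness, the maximality, the
topological restriction and the assumptions on the canonical foliation. For
$S=\emptyset$ it is a bounded $L^2$ curvature theorem for closed non-maximal
data.
\item The flux is measured in a frame which is parallel along the generators.
The sharp trace estimates of \cite{KR,CG2} are not needed. Since the data have
no focal points, the classical focusing argument bounds $\int|\chi|^2ds$ on
each generator. Self-duality of the curvature then controls the parallel frame.
We foliate by surfaces of prescribed transversal expansion; compare the
constant expansion foliations of \cite{Sa}.
\item From \cite{CG} we take the scheme of extending a maximal slice, evolving
it by \cite{KRS}, and running the energy estimate in the resulting spacetime.
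We also follow \cite{CG} in comparing the two time directions through an $L^4$
bound, and in treating the curvature term on the boundary of the slice. Our
slices are thin slabs with two boundary components, so the scheme has to be
localised along $S$. The coercivity supplied by the round sphere in \cite{CG}
is replaced by the quartic term of the Bochner formula, as in the argument of
Cheng and Yau \cite{CY}.
\item We use \cite{KRS} and \cite{Cz1} as black boxes. As in \cite{CG}, this
includes the trilinear estimate of \cite{KRS} in localised form.
\item The time we obtain is not explicit, so the unit time of \cite{CG} for
nearly Minkowskian data is not reproved here. We do not treat the vertex of a
cone. We also do not obtain a uniform neighbourhood of the whole null
hypersurfaces, as \cite{Luk} does at higher regularity.
\end{enumerate}

\section{Geometric setup and main results}

\subsection{Curvature flux}
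Let $\D$ be the connection, $\R$ the curvature and $Q$ the Bel--Robinson tensor
of $\g$, see \cite{CK}. A future unit timelike vector $T$ defines the
Riemannian metric $\g+2T\otimes T$, which we use to measure tensors. The
current $\J_T=-Q(T,T,T,\cdot)^\sharp$ is future causal, and
$Q_{TTTT}\simeq|\R|^2$. The \emph{flux} through a piece $E$ of an achronal
hypersurface is
\[
\FF_T(E)=\int_E|\iota_{\J_T}{\rm vol}_\g|.
\]
If $T$ and $T'$ are at hyperbolic distance at most $\varrho$, then
$e^\varrho T-T'$ is future causal, and therefore
$\FF_{T'}\le e^{3\varrho}\FF_T$. On a null hypersurface with generator $L$ and
$\g(T,L)=-1$, the flux is comparable to the squared $L^2$ norm of the null
components $(\alpha,\beta,\rho,\si,\underline\beta)$. It therefore controls
$\R(X,Y)$ for $X,Y$ tangent to the hypersurface.

\subsection{Developments}
Let $\NN$ be the initial hypersurface. Smooth data satisfying the constraint
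and compatibility conditions determine a smooth vacuum metric on a one-sided
neighbourhood of $\NN$, see \cite{Re,Luk,CCW} and \cite[\S6]{CG}. Attaching the
maximal development \cite{CBG} of a spacelike hypersurface in this
neighbourhood gives the maximal globally hyperbolic future development $\MM$,
with past boundary $\NN$. When $\NN$ is an open spacelike hypersurface, we let
$\MM$ be the two-sided development instead.

We use standard causality theory and the following consequence of \cite{CBG}.
The domain of dependence of an acausal spacelike hypersurface in the interior
of $\MM$ embeds into the maximal development of its data. This embedding is
onto in the future direction, and in both directions when $\MM$ is two-sided.

Write $\JJ(p)=\JJ^+(p)\cup\JJ^-(p)$ for the causal future and past of $p$. The
\emph{footprint} of $p$ is $\JJ^-(p)\cap\NN$, or $\JJ^+(p)\cap\NN$ if $p$ lies
to the past of $\NN$. Let $\DD(E)$ be the set of points with footprint in $E$.

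\subsection{Initial data norms and main result}
Fix a smooth Riemannian metric $\ga_0$ on $S$ in case (I), and on $\Si$ in case
(II). It serves to define Sobolev norms. Each null hypersurface is
$[0,1]\times S$, where $s\in[0,1]$ is the affine parameter of its generator,
and the data are smooth there. We measure distances on it with $ds^2+\ga_0$.

In case (I), normalise the generators of $\HH_\pm$ by $\g(L_+,L_-)=-2$ on $S$.
Let $\gd$, $\chi_\pm$ and $\zeta$ be the metric, the null second fundamental
forms and the torsion of $S$. Let $T=\frac12(L_++L_-)$ on $S$, and transport
$T$ parallel along the generators. We assume
\begin{equation}\label{dataI}
\begin{gathered}
\Lambda^{-1}\ga_0\le\gd\le\Lambda\ga_0,\qquad \sup_S\tr\chi_\pm\le\Lambda,
\qquad \FF_T(\HH_\pm)\le\Lambda,\\
\|\gd\|_{W^{1,4}(S)}+\|(\chi_\pm,\zeta)\|_{L^4(S)}
+\|\tr\chi_\pm\|_{H^{1/2}(S)}\le\Lambda .
\end{gathered}
\end{equation}
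In case (II), let $T$ be the unit normal of $\Si$, transported parallel along
the generators of $\HH$, and normalise $\g(L,T)=-1$. We assume
\begin{equation}\label{dataII}
\begin{gathered}
\Lambda^{-1}\ga_0\le g\le\Lambda\ga_0,\qquad
\|g\|_{H^2(\Si)}+\|k\|_{H^1(\Si)}\le\Lambda,\\
\sup_S\tr\chi\le\Lambda,\qquad \FF_T(\HH)\le\Lambda .
\end{gathered}
\end{equation}

\begin{theorem}[Main theorem, version 2]\label{main}
Assume \eqref{dataI} or \eqref{dataII}. There is $\tau=\tau(\Lambda,\ga_0)>0$
such that the following holds.
\begin{enumerate}
\item \textbf{Time of existence.} The points of $\MM$ whose footprint has
diameter at most $\tau$ form a relatively compact subset of $\MM$. In
particular, the metric is smooth on the closure of this set.
\item \textbf{$L^2$-regularity.} A one-sided neighbourhood of $S$ in $\MM$,
with $S$ removed, is foliated by compact maximal hypersurfaces $\Si_t$,
$0<t\le\tau$, with $\pr\Si_t\subset\NN$. They meet the null hypersurfaces in
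sections on which $t/2\le s\le2t$. With a universal constant,
\[
\|\R\|_{L^2(\Si_t)}^2\les\FF_T\big(\NN\cap\JJ^-(\Si_t)\big).
\]
\end{enumerate}
\end{theorem}

\subsection{Wedges}
Scaling reduces Theorem~\ref{main} to a small data theorem, which we now state.
A closed surface $(S,\ga)$ is \emph{$\ep$-flat} if its injectivity radius is at
least $1/\ep$ and its Gauss curvature satisfies $|\nabla^jK_\ga|\le\ep^2$ for
$j\le4$. For a space lying over $S$, the subscript $\ul$ denotes the supremum
of a norm over the parts lying over unit balls of $\ga$.

A \emph{wedge} is a subset $N=N_+\cup N_-$ of $\NN$. Its two smooth faces
$N_\pm\simeq[0,1]\times S$ have coordinates $(v,y)$ and are glued along
$\{v=0\}$. We write $S_v^\pm$ for the level sets of $v$, and
$N_t=\{v\le t\}$. We allow three types, with model directions
$\ell_\pm=(\ell_\pm^0,\ell_\pm^1)$:
\begin{itemize}
\item both faces are null, and $\ell_\pm=(1,\pm1)$;
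\item $N_+$ is null, $N_-$ is spacelike, $\ell_+=(1,1)$ and $\ell_-=(1,-2)$;
\item $\NN$ is an open spacelike hypersurface, and $\ell_\pm=(0,\pm1)$.
\end{itemize}
The first two types are called \emph{convex}, and the third \emph{flat}.

\begin{definition}
$N$ is an \emph{$\ep$-wedge} if $(S,\ga)$ is $\ep$-flat and there is an
orthonormal pair $(n_0,n_1)$ along $N$, continuous and smooth on each face,
with $n_0$ future timelike, such that the following holds. Norms are taken with
respect to $n_0$ and $dv^2+\ga$.
\begin{enumerate}
\item[(W1)] We have $|\pr_v-\ell^0_\pm n_0-\ell^1_\pm n_1|\le\ep$. If $X$ is
tangent to $S_v^\pm$ and $|X|_\ga=1$, then $|\g(X,n_i)|\le\ep$ and
$|\g(X,X)-1|\le\ep$. The tangential derivatives satisfy
$\|\D n_i\|_{L^{16/5}_\ul(N)}\le\ep$.
\item[(W2)] The flux $\FF_{n_0}$ of the part of $N$ over any unit ball is at
most $\ep^2$.
\item[(W3)] For $v>0$, each $S_v^\pm$ has an orthonormal normal pair
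$(m_0,m_1)$ with $|m_i-n_i|\le\ep$ and
\[
\|\D m_i\|_{L^{8/3}_\ul(S_v^\pm)}
+\|\Div_{S_v^\pm}m_i\|_{H^{1/2}_\ul(S_v^\pm)}\le\ep .
\]
\end{enumerate}
\end{definition}

These norms do not grow under magnification. Thus, for $t\le1$, the rescaling
$(\g,\ga,v)\to(t^{-2}\g,t^{-2}\ga,v/t)$ turns $N_t$ into a $C\ep$-wedge.

\begin{theorem}[Small data]\label{small}
There is a universal $\ep_0>0$ such that every $\ep$-wedge with $\ep\le\ep_0$
has the following properties. There is a smooth family of compact spacelike
maximal hypersurfaces $\Si_t$, $0<t\le1$, with $\pr\Si_t=S_t^+\cup S_t^-$ and
$\|\R\|^2_{L^2(\Si_t)}\les\FF_{n_0}(N_t)$. In the convex case they form a
foliation. For $t<1$, the set $\DD(N_t)$ is relatively compact in $\MM$.
\end{theorem}

\subsection{Proof of the main theorem}
Fix a future timelike vector field $Z$ on $\MM$. A \emph{slice} at time $t$ is
a compact spacelike maximal hypersurface $\Si_t$ with boundary
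$S_t^+\cup S_t^-$ which is a graph over $N_t$ along the flow of $Z$. Let $D_t$
be the compact region between $N_t$ and $\Si_t$. In the flat case $\Si_t$ may
cross $N_t$. Replacing $N_t$ by $\Si_t$ in $\NN$ gives an achronal
hypersurface. Hence a causal curve that starts in $D_t$, and is directed
towards $\Si_t$, stays in $D_t$ until it meets $\Si_t$.

Fix a small universal $\de>0$, and let $\ep\le\de^{16}$. Put
$\bar g=dx^2+\ga$ on $\RRR\times S$. A slice is \emph{admissible} if, after
rescaling to $t=1$, it satisfies the following bootstrap assumptions.
\begin{enumerate}
\item[(B1)] There is a diffeomorphism $Y=(x,y')$ from $\Si_t$ onto a domain
$\{b_-(y')\le x\le b_+(y')\}$ in $\RRR\times S$, with $|db_\pm|\le1$ and
$1\le b_+-b_-\le4$, such that
\[
\|Y_*g-\bar g\|_{H^2_\ul}+\|Y_*k\|_{H^1_\ul}\le\de .
\]
It maps $S_t^+$ onto the graph of $b_+$, and
${\rm dist}\big(Y(q),(0,y(q))\big)\le\de$ for $q\in S_t^+$.
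\item[(B2)] On $\pr\Si_t$, the unit normal $T$ of $\Si_t$ is at hyperbolic
distance at most $1$ from $n_0$.
\item[(B3)] For $q\in N_t$, we have ${\rm dist}(y',y(q))\le20$ on
$\JJ(q)\cap\Si_t$.
\end{enumerate}

\textbf{Step 1.} The bootstrap can be started.

\begin{proposition}[Local existence]\label{start}
For small $t>0$ there is a smooth family of admissible slices.
\end{proposition}

\textbf{Step 2.} The bootstrap assumptions improve.

\begin{proposition}[Improvement]\label{improve}
An admissible slice satisfies {\rm(B1)--(B3)} for a new chart $Y$, with the
bounds $\de$, $1$ and $20$ halved and with
$\frac32\le b_+-b_-\le\frac72$. Moreover,
$\|\R\|^2_{L^2(\Si_t)}\les\FF_{n_0}(N_t)$.
\end{proposition}

\textbf{Step 3.} The family can be continued.

\begin{proposition}[Continuation]\label{continue}
If $\Si_t$ is admissible and $t_1<t$, then $\DD(N_{t_1})$ is relatively
compact. A smooth family of admissible slices on $(0,t_*)$ extends to $t_*$,
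and beyond $t_*$ if $t_*<1$.
\end{proposition}

These propositions give admissible slices for all $t\in(0,1]$. Their lapse
solves $\triangle n=|k|^2n$. In the convex case it is positive on the boundary,
hence everywhere, so the slices form a foliation. This proves
Theorem~\ref{small}.

\textbf{Step 4.} After scaling, the data of Theorem~\ref{main} provide
$\ep$-wedges. We show this in Section~\ref{secdata}, which completes the proof.

\subsection{Organisation of the paper}
Section~\ref{secpre} collects prerequisites. Section~\ref{seclow} proves
Proposition~\ref{improve}, and Section~\ref{secloc} proves
Propositions~\ref{start} and~\ref{continue}. Section~\ref{secdata} treats the
initial hypersurfaces. The appendices contain the proofs of
Proposition~\ref{ext} and Lemma~\ref{coords}.

\section{Calculus inequalities and prerequisite results}\label{secpre}

\subsection{Calculus on Lipschitz domains}
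We use the Sobolev, Morrey and trace inequalities on uniformly Lipschitz
domains. On a surface, $H^{1/2}\subset L^4$, and $H^{1/2}$ is invariant under
bi-Lipschitz maps. Functions in $W^{1,8/3}$ of a surface are multipliers of
$H^{1/2}$, and they are traces of $W^{1,4}$ functions.

Let $\Omega\subset\RRR^3$ be a compact Lipschitz domain, star-shaped with
respect to a ball $B$. Let $\KK$ be the average of Poincar\'e's homotopy
operators over centres in $B$, with a smooth weight of integral one. Then
$d\KK+\KK d=1$ in positive degree, and $\KK$ maps $H^m$ to $H^{m+1}$
\cite{CM}. Its norm involves finitely many derivatives of the weight. The
restriction of $\KK F$ to $\Omega$ depends only on $F|_\Omega$.

\begin{lemma}[Saint-Venant]\label{SV}
For a smooth symmetric tensor $h$ on $\Omega$ there is a smooth $\xi$ with
$\|\xi\|_{H^3}\les\|h\|_{H^2}$ and
$\|h-2\,{\rm Sym}\,\pr\xi\|_{H^2}\les\|{\rm curl\,curl}\,h\|_{L^2}$.
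\end{lemma}
\begin{proof}
Put $\Gamma_{ij}=(\pr_ih_{jl}-\pr_jh_{il})dx^l$,
$\omega_{ij}=\KK\Gamma_{ij}$ and $c_l=(h_{jl}+\omega_{jl})dx^j$. The cyclic sum
of the components of $\Gamma$ vanishes. Hence $dc$ is a linear combination of
the components of $\Gamma-d\omega=\KK d\Gamma$, and $d\Gamma$ is
${\rm curl\,curl}\,h$. Take $\xi=\frac12\KK c$.
\end{proof}

\subsection{An extension procedure for the constraint equations}
Czimek \cite{Cz1} proved the following when $\Omega$ is a round ball. We deduce
the general case in Appendix~\ref{appext}. Here $e$ is the Euclidean metric,
and the weighted spaces are those of \cite{Cz1}.

\begin{proposition}\label{ext}
Let $(g,k)$ be smooth maximal vacuum data on $\Omega$ with
$\|g-e\|_{H^2}+\|k\|_{H^1}\le\de$ small. They extend to smooth asymptotically
flat maximal vacuum data on $\RRR^3$ with
$\|g-e\|_{H^2_{-1/2}}+\|k\|_{H^1_{-3/2}}\les\de$ and with all higher norms
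finite. The constants depend only on $B$ and on the diameter and Lipschitz
character of $\Omega$.
\end{proposition}

\subsection{The bounded $L^2$ curvature theorem}
The following is \cite[Theorem 2.10]{KRS}, together with estimates established
in its proof; see also \cite[\S3.5, \S4.6, Appendix C]{CG}. The time interval
has been adjusted by scaling.

\begin{theorem}\label{KRS}
Let $\de$ be small. The development of the extended data of
Proposition~\ref{ext} contains a slab $\{|\ttt|\le3\}$ foliated by maximal
hypersurfaces. Their normal $\Tt$ and lapse $\tilde n$ satisfy
\begin{equation}\label{KRSest}
\|(\tilde n-1,\nabla\tilde n)\|_{L^\infty}+\|\D\Tt\|_{L^\infty_{\ttt}L^4}
+\|(\R,\D^2\Tt)\|_{L^\infty_{\ttt}L^2}\les\de .
\end{equation}
The slab is smooth, and $\R$ and $\D\Tt$ are bounded on it. For every compact
subset $V$ of the slab, the second fundamental form $\tilde k$ satisfies
\begin{equation}\label{tri}
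\int_V|Q_{ij\Tt\Tt}\tilde k^{ij}|\les\de\,\mathfrak F(V),\qquad
\mathfrak F(V):=\sup_f\int_V|\J_{\Tt}(f)| .
\end{equation}
The supremum is over Lipschitz functions $0\le f\le1$ that are non-increasing
along future causal curves.
\end{theorem}

Estimate \eqref{tri} is the trilinear estimate of \cite[\S11]{KRS}, localised
as in \cite[\S4.6]{CG}. We recall why its proof applies to any $V$. In
\cite{KRS} one has $\tilde k={\rm curl}\,B+\mathcal E$ with
$\|\mathcal E\|_{L^2L^\infty}\les\de$, and $B$ is represented as a
superposition of plane waves. The phases $u_\alpha$ are optical functions with
$|\nabla u_\alpha|\simeq1$ and null generators $L_\alpha$. The curl makes one
index of $Q$ tangent to the wave fronts, and such components contain no
$\underline\alpha^2$ term. This gives the pointwise bound
\[
|Q_{ij\Tt\Tt}\tilde k^{ij}|\les|\mathcal E||\R|^2
+|\R|\int G_\alpha(u_\alpha)\,Q(\Tt,\Tt,\Tt,L_\alpha)^{1/2}\,d\mu(\alpha),
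\]
where $\int\|G_\alpha\|_{L^2(\RRR)}\,d\mu\les\de$. By the coarea formula,
$\mathfrak F(V)$ bounds the flux through the part in $V$ of almost every level
set of $\ttt$ or of $u_\alpha$. In particular
$\int_V|\R|^2\les\mathfrak F(V)$. Now \eqref{tri} follows by the
Cauchy--Schwarz inequality.

We also need spacetime coordinates on the slab. They are constructed in
Appendix~\ref{appcoords}.

\begin{lemma}\label{coords}
The slab has Lipschitz, piecewise smooth coordinates
$(\ttt,z)\in[-3,3]\times\RRR^3$ in which $\g=-d\ttt^2+|dz|^2+O(\de)$. On
$\{\ttt=0\}$, $z$ is the given coordinate system.
\end{lemma}

\section{Low regularity estimates}\label{seclow}

We prove Proposition~\ref{improve}. Rescale to $t=1$, and write $\Si$, $S^\pm$
and $D$ for $\Si_1$, $S_1^\pm$ and $D_1$. Let $D^-$ and $D^+$ be the parts of
$D$ to the past and to the future of $\Si$. The part $D^+$ matters only in the
flat case, and it is always handled by reversing time. All implicit constants
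are universal.

\subsection{First consequences of the bootstrap assumptions}
Let $\nu$ be the outward unit normal of $\pr\Si$ in $\Si$, and $\Theta$ the
corresponding second fundamental form. On $\pr\Si$, let $\eta$ be the
tangential part of $k$, and $\kappa$ the tangential part of $k(\nu,\cdot)$. The
pair $(T,\pm\nu)$ is a boost of $(m_0,m_1)$ by a bounded angle $\vartheta$, and
$d\vartheta=\pm\kappa+O(|\D m_0|)$. Thus $\vartheta$ is bounded in
$W^{1,8/3}_\ul$, and (W3) gives
\begin{equation}\label{bdry}
\|(\Theta,\eta)\|_{L^{8/3}_\ul(\pr\Si)}+\|\tr\eta\|_{H^{1/2}_\ul(\pr\Si)}
\les\ep .
\end{equation}
The Christoffel symbols of $g$ relative to $\bar g$ have traces of size $\de$
in $L^4_\ul$. So \eqref{bdry} gives
$\|\nabla^2b_\pm\|_{L^{8/3}_\ul}\les\de$. By Morrey's inequality, the
derivative of $b_\pm$ along a geodesic of length $r\ge1$ varies by $O(\de r)$.
As $b_\pm$ are bounded, the choice $r=\de^{-1/2}$ yields
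\begin{equation}\label{slope}
|db_\pm|\les\de^{1/2}.
\end{equation}

\subsection{Construction of a local background spacetime}\label{secbg}
Fix $y_0\in S$, use normal coordinates centred at $y_0$, and let
$P=\{|y'|\le1000\}\subset\Si$. By \eqref{slope}, $Y(P)$ is a uniformly
Lipschitz domain, star-shaped with respect to a ball of radius $1/4$. We extend
its data by Proposition~\ref{ext}, and apply Theorem~\ref{KRS} and
Lemma~\ref{coords}. Write $z=(z^1,z')$, so that $z'=y'$ on $P$.

The causal future or past of a point with $|\ttt|=h$ meets $\{\ttt=0\}$ in a
set containing a ball of radius $(1-C\de)h$. Since $P$ has width at most $4$,
its domain of dependence lies in $\{|\ttt|\le2.1\}$.

Let
\[
U=\{r\in D:\ \JJ(r)\cap\Si\subset\{|y'|<1000\}\},
\]
which is relatively open in $D$. The points of $U\setminus\NN$ lie in the
domain of dependence of the interior of $P$, so they embed isometrically into
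the slab. This embedding extends smoothly to $U$. Indeed, join each point to
$P$ by the geodesic tangent to $Z$, and follow the corresponding geodesic of
the slab back from $P$. That geodesic stays in a compact set, so it exists for
the required parameter time. We use the embedding to regard $\Tt$, $\ttt$ and
$z$ as defined on $U$.

Every point of $D$ lies on a flow line of $Z$ between $N$ and $\Si$. So (B3)
shows that $r\in U$ whenever $\JJ(r)\cap\Si$ meets $\{|y'|\le950\}$.
Conversely, for $r\in U$ the set $\JJ(r)\cap\Si$ lies within distance $3$ of
$z(r)$. It follows that
\begin{equation}\label{cpt}
U\cap\{|z'|\le900\}\ \text{is compact},\qquad
N':=N\cap\{|y|\le500\}\subset U\cap\{|z'|\le523\}.
\end{equation}
We may therefore use cut-off functions of $z'$ in the divergence theorem on
$D^\pm$.

\subsection{Comparison of the two time directions on $N$}
Let $\phi=|\D\Tt|$. Let $w(z')$ be a cut-off equal to $1$ for $|z'|\le600$ and
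to $0$ for $|z'|\ge700$. Since $\Div\Tt=0$, the divergence theorem for
$w\phi^4\Tt$ gives
\begin{equation}\label{L4}
\int_{N'}\phi^4\,|\iota_{\Tt}{\rm vol}_\g|\les\int_P\phi^4
+\int_{U}\phi^3\big(|\D^2\Tt|+\phi^2+\phi\big)\les\de^4 .
\end{equation}
Here we used \eqref{KRSest} and $H^1\subset L^6$ on the level sets of $\ttt$.

Let $\varrho$ be the hyperbolic distance between $\Tt$ and $n_0$ on $N'$. By
(W1),
\[
|d\varrho|\les e^\varrho\phi+|\D n_0|,\qquad
|\iota_{\Tt}{\rm vol}_\g|\gtrsim e^{-\varrho}\,dv\,dy .
\]
Hence $|d\,e^{-5\varrho/4}|\les e^{-\varrho/4}\phi+|\D n_0|$, and this is
$O(\de)$ in $L^{16/5}(N')$ by \eqref{L4}. As $16/5>3$, the oscillation of
$e^{-5\varrho/4}$ on $N'$ is $O(\de)$. On $S^+$ we have $\Tt=T$, so (B2) gives
$\varrho\le2$ on $N'$.

Write $\Tt=\alpha n_0+\beta n_1+\xi$ with $\xi$ orthogonal to $n_0$ and $n_1$.
The gradients of $\alpha$, $\beta$ and $|\xi|$ are $O(\phi+|\D n_i|)$, so these
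functions have oscillation $O(\de)$. Since $\Tt$ is normal to $S^+$, we get
$\xi=O(\de)$. Moreover
\[
\pr_v\ttt=\alpha\ell_\pm^0-\beta\ell_\pm^1+O(\de)\quad\text{on }N_\pm .
\]
Now $\ttt=0$ on both $S^+$ and $S^-$, while $\ell_+^0=\ell_-^0$ and
$\ell_+^1\ne\ell_-^1$. Integrating in $v$ on both faces and subtracting gives
$\beta=O(\de)$. We conclude that
\begin{equation}\label{angle}
|\Tt-n_0|\les\de,\qquad|\pr_v\ttt|\le1+C\de,\qquad
|\pr_vz|\le|\ell^1_\pm|+C\de\quad\text{on }N' .
\end{equation}
Since $y_0$ is arbitrary, this improves (B2). Integrating \eqref{angle} from
$S^+$ gives $|z'-y|\le4$ and $|\ttt|\le1+C\de$ on $N'$. Hence (B3) holds with
$6$ in place of $20$.

To control the width, take $w(z')$ equal to $1$ for $|z'|\le200$ and to $0$ for
$|z'|\ge201$. Since $\Tt(z)=O(\de)$, the divergence theorem for $w\Tt$ gives
\[
\int_\Si w=\int_Nw\,|\ell^1_\pm|\,dv\,dy+O(\de).
\]
We have $\ell_+^1-\ell_-^1\in\{2,3\}$ and $|z'-y|\le4$. Together with
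\eqref{slope} this yields
\begin{equation}\label{width}
1.8\le b_+-b_-\le3.3 .
\end{equation}

\subsection{Energy estimate for the curvature}
Let $V=\{r\in U\cap D^-:|z'|+2\ttt\le2\}$. It is compact by \eqref{cpt}, and
$N\cap V\subset\{|y|\le30\}$ by (B3). The function $|z'|+2\ttt$ increases along
future causal curves. Let $f$ be as in \eqref{tri}. Apply the divergence
theorem to $f\J_{\Tt}$, multiplied by non-increasing cut-offs of $|z'|+2\ttt$
that converge to the indicator of $V$. The derivative of the cut-off has a
favourable sign, so
\[
\int_{\Si\cap V}f\,Q_{\Tt\Tt\Tt\Tt}+\int_V|\J_{\Tt}(f)|
\le\FF_{\Tt}(N\cap V)+\int_V|\Div\J_{\Tt}| .
\]
In particular $\mathfrak F(V)$ is finite. The Bianchi identity gives
\[
|\Div\J_{\Tt}|\les|Q_{ij\Tt\Tt}\tilde k^{ij}|+|\nabla\tilde n||\R|^2 .
\]
By \eqref{KRSest} and \eqref{tri}, the integral of this over $V$ is at most
$C\de\,\mathfrak F(V)$. We take the supremum over $f$ and absorb this term. We
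then take $f=1$, use \eqref{angle}, and add the same estimate for $D^+$. The
result is
\begin{equation}\label{energy}
\int_{\Si\cap\{|y'|\le2\}}|\R|^2\les\FF_{n_0}\big(N\cap\{|y|\le30\}\big).
\end{equation}
Summing over a cover of bounded overlap proves the last assertion of
Proposition~\ref{improve}. By (W2), we also have
$\|\R\|_{L^2_\ul(\Si)}\les\ep$.

\subsection{Elliptic estimate for $k$}
Let $E$ and $H$ be the electric and magnetic parts of $\R$ on $\Si$. We recall
from \cite{CK} that
\[
\tr k=0,\quad\Div k=0,\quad{\rm curl}\,k=H,\quad{\rm Ric}=E+k^2,\quad
|\Div H|\les|k||\R| .
\]
Put $\Xi_b=k^{ac}\nabla_ak_{bc}$. Commuting derivatives, and using
$\tr k^4=\frac12|k|^4$, gives the Bochner identity
\begin{equation}\label{bochner}
|\nabla k|^2+|k|^4=\Div\Xi+O\big(|\R|^2+|\R||k|^2\big).
\end{equation}
Let $w(y')$ equal $1$ on the unit ball, vanish outside the ball of radius
$\ep^{-1/4}$, and satisfy $|\nabla w|\les\ep^{1/4}$. Its support is covered by
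$O(\ep^{-1/2})$ unit patches. Multiply \eqref{bochner} by $w^4$ and integrate.
Young's inequality and \eqref{energy} give
\begin{equation}\label{boch2}
\int_\Si w^4\big(|\nabla k|^2+|k|^4\big)\les\int_\Si|\nabla w|^4+\ep^{3/2}
+\Big|\int_{\pr\Si}w^4\,\Xi_\nu\Big| ,
\end{equation}
and $\int|\nabla w|^4\les\ep^{1/2}$.

On the boundary we use $\Div k=0$ to remove the normal derivatives. With $\Nd$
and $\Div$ now taken on $\pr\Si$, we find
\[
\Xi_\nu=\eta\cdot\Nd\kappa-\kappa\cdot\Nd\tr\eta-\kappa\cdot\Div\eta
+\tr\eta\,\Div\kappa+O(|\Theta||k|^2).
\]
We integrate the first and fourth terms by parts. The Codazzi equation gives
$\kappa\cdot(\Div\eta-\Nd\tr\eta)=\pm H(\nu,\nu\times\kappa)
+O(|\Theta||k|^2)$. Therefore
\[
\int_{\pr\Si}w^4\,\Xi_\nu=-\int_{\pr\Si}w^4\big(4\kappa\cdot\Nd\tr\eta
\pm2H(\nu,\nu\times\kappa)\big)
+O\Big(\int_{\pr\Si\cap\,{\rm supp}\,w}|\Theta||k|^2+|\eta||k|\Big).
\]
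We claim that each term contributes $O(\ep)$ per unit patch.
\begin{itemize}
\item For the error terms, use \eqref{bdry} and
$\|k\|_{L^4_\ul(\pr\Si)}\les\de$.
\item The first term is bounded by
$\|\kappa\|_{H^{1/2}}\|\tr\eta\|_{H^{1/2}}$, because $\nu$ and the induced
metric lie in $W^{1,8/3}$. Now use \eqref{bdry}.
\item For the second, extend $\nu$ to a field bounded in $W^{1,4}_\ul(\Si)$,
and put $X=\nu\times k(\nu,\cdot)$. Then $\|X\|_{H^1_\ul}\les\de$. Write the
term as the integral over $\Si$ of $\Div(w^4H\cdot X)$. On each patch this is
bounded by $\|\R\|_{L^2}(\|X\|_{H^1}+\|k\|_{L^4}\|X\|_{L^4})\les\ep$.
\end{itemize}
The right-hand side of \eqref{boch2} is thus $O(\ep^{1/2})$. Since
$\ep\le\de^{16}$,
\begin{equation}\label{kimp}
\|k\|_{H^1_\ul}+\|{\rm Ric}\|_{L^2_\ul}\les\ep^{1/8}\les\de^2 .
\end{equation}

\subsection{Improvement of the chart}
On $\{|y'|\le10\}$ write $g=e+h$. In dimension three the Ricci tensor
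determines the curvature, so \eqref{kimp} gives
$\|{\rm curl\,curl}\,h\|_{L^2}\les\de^2$. Lemma~\ref{SV} provides $\xi$ with
\begin{equation}\label{xi}
\|\xi\|_{H^3}\les\de,\qquad\|h-2\,{\rm Sym}\,\pr\xi\|_{H^2}\les\de^2 .
\end{equation}
In the coordinates $Y+\xi$, the metric is $e+O(\de^2)$ in $H^2$.

By \eqref{bdry}, the image of $S^+$ in these coordinates has Euclidean second
fundamental form $O(\de^2)$ in $L^{8/3}$. It is therefore $O(\de^2)$-close to a
plane in $C^1$. By (W1), its parametrisation by $y$ preserves distances on
$\{|y|\le8\}$ up to $O(\de^2)$. Hence this parametrisation is uniformly
$O(\de^2)$-close to an isometric embedding of the disc. It is also
$O(\de)$-close to $y\mapsto(0,y)$. After composing with a rigid motion within
$O(\de)$ of the identity, which preserves \eqref{xi}, we have
\begin{equation}\label{anchor}
Y+\xi=(0,y)+O(\de^2)\quad\text{on }S^+\cap\{|y|\le8\}.
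\end{equation}

Let $\xi_i$ and $\xi_j$ be the vector fields obtained at two centres at
distance at most $4$. Changes of normal coordinates contribute only $O(\ep)$.
On a common patch, ${\rm Sym}\,\pr(\xi_i-\xi_j)=O(\de^2)$ in $H^2$. The second
derivatives of a vector field are linear combinations of first derivatives of
its symmetrised gradient. So $\xi_i-\xi_j$ is $O(\de^2)$-close in $H^3$ to an
infinitesimal rigid motion. That motion is $O(\de^2)$ on $S^+$ by
\eqref{anchor}, and is therefore $O(\de^2)$ itself.

Glue the $\xi_i$ by a partition of unity into a field $\xi$, and replace $Y$ by
$\exp_Y\xi$. Then \eqref{xi} and \eqref{anchor} hold on every patch. The new
chart is $O(\de)$-close to the old one in $C^1$. By \eqref{slope},
\eqref{width} and \eqref{kimp}, it satisfies the improved form of (B1), and
(B3) holds with $10$. This proves Proposition~\ref{improve}.

\section{Classical local existence and continuation}\label{secloc}

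In this section constants may depend on the smooth data. Where necessary, the
metric is extended smoothly across the boundary of $\MM$. The linearised
maximal surface operator is $\triangle-|k|^2$, and it is invertible under
Dirichlet conditions. By the implicit function theorem, a slice therefore
belongs to a locally unique smooth family of slices. In the convex case these
stay in $\MM$, because they are transversal to $N$.

\subsection{Proof of Proposition~\ref{start}}
For small $t$, join the points of $S_t^+$ and $S_t^-$ with the same $y$ by
short geodesics. After rescaling by $t$, the resulting hypersurface converges
to a flat slab in Minkowski space as $t\to0$. The convergence is smooth, and
uniform over unit patches. The Dirichlet Laplacians are uniformly invertible in
H\"older spaces, by the maximum principle and Schauder estimates. So the
implicit function theorem gives a slice at distance $o(1)$ from this
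hypersurface.

Use as chart $y$ and the affine parameter of the geodesics, the latter ranging
over $[\ell_-^1-\ell_+^1,0]$. By (W1), the rescaled metric is $\bar g+O(\ep)$.
Its derivatives and $k$ are $o(1)$, and $T=n_0+O(\ep)+o(1)$. Hence (B1) and
(B2) hold. Assumption (B3) holds because it holds with a margin in the flat
limit. \qed

\subsection{Proof of Proposition~\ref{continue}}
\emph{Compactness of $\DD(N_{t_1})$.} Let $\Si_t$ be admissible and $t_1<t$.
Rescale to $t=1$. Consider $p\in\DD(N_{t_1})\setminus D_t$. Every inextendible
causal curve through $p$ meets $\Si_t$. It cannot do so near $\pr\Si_t$, since
the footprint of $p$ would then contain a point with $v>t_1$. Thus $p$ lies in
the domain of dependence of a fixed compact subset $C$ of the interior of
$\Si_t$.

Move from $\Si_t$ to $p$ along a timelike curve. The $y'$-diameter of the set
$\JJ(\cdot)\cap\Si_t$ varies continuously. While it is at most $100$, the point
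lies in the domain of dependence of a patch $P$, and the diameter is then at
most $5$ by Section~\ref{secbg}. So it is at most $5$ at $p$.

Consequently, finitely many domains of dependence of sets
$C\cap\{|y'|\le10\}$ cover all such $p$. Each of them is compact in the
corresponding slab, and lies in the domain of dependence of the interior of
$P$. By maximality, its future part is a compact subset of $\MM$. In the flat
case the same is true of its past part. This proves the first assertion.

\emph{The slices stay in a compact set.} Let $t_*/2\le t<t_*$. Fix a smooth
unit timelike field $T_0$ and a compact neighbourhood $\mathcal W$ of
$N_{t_*}$. Let $\varrho_0$ be the hyperbolic distance between $T_0$ and the
normal of $\Si_t$. It is bounded on $\pr\Si_t$ by (B2). On
$\Si_t\cap\mathcal W$ we have $|\nabla e^{-\varrho_0}|\les|k|+1$, and $k$ is
bounded in $L^6$.

Apply Morrey's inequality on balls of $\Si_t$ centred on the boundary. As long
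as a small ball stays in $\mathcal W$, the function $\varrho_0$ is bounded on
it. The ball then has small diameter in $\MM$, and cannot reach the boundary of
$\mathcal W$. So there is $r>0$, independent of $t$, such that the $r$-collar
of $\pr\Si_t$ lies in $\mathcal W$.

By \eqref{angle}, for $q\in N_t$ the set $\JJ(q)\cap\Si_t$ lies within distance
$C(t-v(q))$ of $\pr\Si_t$. Choose $t_1<t_*$ with $C(t_*-t_1)<r$. Then the
points of $\Si_t$ outside the collar lie in $\DD(N_{t_1})$, which is relatively
compact.

\emph{Passage to the limit.} We use Bartnik's gradient estimate
\cite[Theorem 3.1]{Ba}. It states that, for compact maximal hypersurfaces in a
fixed compact region, $\varrho_0$ is bounded in terms of the region and of its
supremum on the boundary. The $\Si_t$ are therefore graphs solving a uniformly
elliptic equation, with bounded gradient and smooth boundary data. Elliptic
regularity bounds all their derivatives. A subsequence converges to a slice
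$\Si_{t_*}$. By local uniqueness, the family through $\Si_{t_*}$ continues the
given one.

Finally, the norm of $g-Y^*\bar g$ in (B1) is equivalent to its intrinsic
$H^2_\ul$ norm on $(\Si_t,g)$. Also, the intersection of a causal curve with
$\Si_t$ depends continuously on $t$. Transport $Y$ along the smooth family.
The improved bounds of Proposition~\ref{improve} at a time $t$ close to $t_*$
then imply (B1)--(B3) on an interval about $t$, whose length is independent of
$t$. For $t$ close enough to $t_*$, this interval contains $t_*$ in its
interior. \qed

\section{Control of the initial hypersurfaces}\label{secdata}

\subsection{Null faces}
Let $\HH\simeq[0,3]\times S$ be a null hypersurface with affine generator
$L=\pr_s$. On $S_0=\{s=0\}$, let $\Lb$ be the conjugate null normal, with
$\g(L,\Lb)=-2$, and let $\chi$ and $\chib$ be the second fundamental forms of
$L$ and $\Lb$. Transport $\Lb$ parallel along $L$, and put
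$n_0=\frac12(L+\Lb)$ and $n_1=\pm\frac12(L-\Lb)$.

\begin{proposition}\label{null}
Let $\ga$ be $\ep$-flat, with $\ep$ small. Assume that $\HH$ satisfies
{\rm(W2)}, that
\begin{equation}\label{ray}
\|\tr\chi\|_{L^\infty(\HH)}+\|\chi\|_{L^\infty_yL^2_s}\le\ep ,
\end{equation}
and that on $S_0$
\[
\|\gd-\ga\|_{W^{1,4}_\ul}+\|(\chi,\chib,\zeta)\|_{L^4_\ul}
+\|(\tr\chi,\tr\chib)\|_{H^{1/2}_\ul}\le\ep .
\]
Then there is a foliation $(S_v)_{0\le v\le1}$ with $s=(1+O(\ep))v$ which
satisfies {\rm(W1)--(W3)} with $C\ep$ in place of $\ep$ and with
$\ell=(1,\pm1)$.
\end{proposition}

\begin{proof}
All norms in this proof are uniformly local in $y$. They are finite by
smoothness, so small multiples of them can be absorbed.

\textbf{Step 1. The parallel frame.} Over each normal coordinate disc of radius
$10$, orthonormalise $\pr_1,\pr_2$ on $S_0$ to obtain $e_1,e_2$. Transport
these parallel along $L$. Frames over overlapping discs differ by rotations
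that are independent of $s$ and have derivatives $O(\ep)$ in $L^4$. Such
changes affect the norms below only by constant factors and by $O(\ep)$.

Let $A$ be the connection matrix of $(L,\Lb,e_1,e_2)$ along $\HH$. Then
$A(L)=0$, $\|A|_{s=0}\|_{L^4}\les\ep$, and
\begin{equation}\label{struct}
\pr_sA_a=\R(L,\pr_a),\qquad
\pr_1A_2-\pr_2A_1=G:=\R(\pr_1,\pr_2)-[A_1,A_2].
\end{equation}
Write $\pr_a=J_a^Be_B+f_aL$. Then $\pr_sJ=\chi J$, $|\pr_sf|\les|A|$, and
$f=0$ on $S_0$. By \eqref{ray},
\[
\|J-I\|_{L^\infty}+\|\pr_sJ\|_{L^\infty_yL^2_s}\les\ep .
\]
The flux bounds $\R(L,e_B)$ and $\R(e_1,e_2)$ in $L^2$. Hence
\begin{equation}\label{Alow}
\|\pr_sA\|_{L^2_yL^2_s}+\|A\|_{L^2_yL^\infty_s}\les\ep .
\end{equation}

Let $\mathcal A=\|A\|_{L^4_yL^2_s}$. We claim that $\mathcal A\les\ep$. Since
$\|f\|_{L^4_yL^\infty_s}\les\mathcal A$, H\"older's inequality gives
\begin{equation}\label{G}
\|G\|_{L^{4/3}_yL^2_s}\les\ep+\ep\mathcal A .
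\end{equation}
The Hodge star is a complex structure on $\mathfrak{so}(1,3)$. In vacuum the
left and right duals of $\R$ agree, and ${}^*(L\wedge e_1)=\pm L\wedge e_2$. So,
for a suitable choice of the sign of $i$,
\[
\R(L,e_2)=i\,\R(L,e_1).
\]
Thus $\pr_sA_a=j_a\R(L,e_1)$, where $j_a=J_a^1+iJ_a^2$. Put
\[
A^\pm=A_1\pm iA_2,\qquad\mu=\frac{j_1+ij_2}{j_1-ij_2}.
\]
Then $\|\mu\|_{L^\infty}+\|\pr_s\mu\|_{L^\infty_yL^2_s}\les\ep$, and the
curvature cancels in
\[
\pr_s(A^+-\mu A^-)=-(\pr_s\mu)A^- .
\]
Integrating along the generators gives
$\|A^+\|_{L^4_yL^2_s}\les\ep+\ep\mathcal A$. The second equation in
\eqref{struct} reads
\[
(\pr_1+i\pr_2)A^-=(\pr_1-i\pr_2)A^+-2iG .
\]
Apply the Calder\'on--Zygmund and Hardy--Littlewood--Sobolev inequalities for
functions with values in $L^2_s$. With \eqref{Alow} and \eqref{G} they give
\[
\|A^-\|_{L^4_yL^2_s}\les\|A^+\|_{L^4_yL^2_s}+\|G\|_{L^{4/3}_yL^2_s}
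+\|A\|_{L^2_yL^2_s}\les\ep+\ep\mathcal A .
\]
This proves the claim.

Let $m(y)=\sup_s|A|$. We have
$m^2\les\|A\|_{L^2_s}(\|A\|_{L^2_s}+\|\pr_sA\|_{L^2_s})$ and
$\|A\|_{L^4_s}^2\le m\|A\|_{L^2_s}$. Hence
\begin{equation}\label{m}
\|m\|_{L^{8/3}}+\|A\|_{L^{16/5}(\HH)}+\|f\|_{L^4_yL^\infty_s}\les\ep .
\end{equation}

\textbf{Step 2. The foliation.} Consider a section $s=\si(y)$, and define its
slope $p$ by $J_a^Bp_B=\pr_a\si+f_a$. The vectors $\hat e_B=e_B+p_BL$ form an
orthonormal tangent frame. The conjugate null normal is
$\Lb_\si=\Lb+2p_Be_B+|p|^2L$.

Suppose that $|p|\le1$. Then the torsion $\zeta$ of the section and the
connection form $\omega$ of $(\hat e_1,\hat e_2)$ are $O(m)$. Also
$\chib_{AB}=2\hat e_A(p_B)+O(m)$. As $\chib$ is symmetric,
\begin{equation}\label{CR}
\hat e_1p_1+\hat e_2p_2=\tfrac12\tr\chib+O(m),\qquad
\hat e_1p_2-\hat e_2p_1=O(m).
\end{equation}
We define $S_v=\{s=\si_v(y)\}$ by $\si_0=0$ and
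\begin{equation}\label{fol}
\tr\chib[\si_v]=\tr\chib[0]+2(\si_v-v).
\end{equation}
By the null structure equation for $\tr\chib$ and the Gauss equation
\cite{CK}, see also \cite[\S2]{CG2}, the linearisation of $\tr\chib[\si]$ is
\[
\mathcal La=2\triangle_{\gd}a-4\zeta\cdot\Nd a
+\big(2|\zeta|^2-2\Div\zeta-2K-\tr\chi\tr\chib\big)a ,
\]
where $K$ is the Gauss curvature of the section.

We solve \eqref{fol} by continuity in $v$, under the assumptions $|p|\le1$ and
$|\si_v-v|\le1$. We have $\gd=\ga+O(\ep)$ in $L^\infty$ and
$K\,d\mu_{\gd}=\pm d\omega$. The quantities $\zeta$, $\omega$ and $\tr\chib$
are $O(\ep)$ in $L^{8/3}$. Moreover $W^{1,8/3}\subset L^\infty$ and
$L^{4/3}\subset W^{-1,8/3}$. Hence, in weak form, $\mathcal L$ differs from
$2\triangle_\ga$ by an operator of norm $O(\ep)$ from $W^{1,8/3}$ to
$W^{-1,8/3}$.

Between these uniformly local spaces, $\triangle_\ga-1$ has an inverse with a
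universal bound. This follows from the energy estimate with exponential weights
and interior regularity. So $\mathcal L-2$ is invertible, and the implicit
function theorem applies to \eqref{fol}. The lapse $a=\pr_v\si_v$ solves
$(\mathcal L-2)(a-1)=-\mathcal L1$. Therefore
\begin{equation}\label{lapse}
\|a-1\|_{W^{1,8/3}(S_v)}+\|\si_v-v\|_{W^{1,8/3}(S_v)}\les\ep .
\end{equation}
With \eqref{m} this gives $\|p\|_{L^{8/3}}\les\ep$. The system \eqref{CR} is a
perturbation of the Cauchy--Riemann system with coefficients $O(\ep)$ in
$L^\infty$. Consequently
\begin{equation}\label{p}
\|p\|_{L^\infty}\les\|p\|_{W^{1,8/3}(S_v)}\les\ep .
\end{equation}
This improves both assumptions.

Since $f$ is smooth, \eqref{p} bounds $d\si_v$. The equation \eqref{fol} has
the form $\gd^{ab}(y,\si)\pr_a\pr_b\si=F(v,y,\si,d\si)$ with smooth
coefficients. So all derivatives of $\si_v$ remain bounded, and the foliation
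exists up to $v=1$. It starts into $\{s>0\}$ because $a>0$.

In the coordinates $(v,y)$ we have $\pr_v=aL$ and $\pr_a=J_a^B\hat e_B$. Now
(W1) follows from \eqref{m}, \eqref{lapse} and \eqref{p}. For (W3), take
$m_0=\frac12(L+\Lb_\si)$ and $m_1=\pm\frac12(L-\Lb_\si)$. Their derivatives are
$O(m+|dp|)$. By \eqref{fol} and \eqref{lapse}, $\tr\chib$ is $O(\ep)$ in
$H^{1/2}(S_v)$. It remains to prove the same for $\tr\chi$.

\textbf{Step 3. The expansion $\tr\chi$.} We work in the coordinates $(v,y)$.
Write $\Delta_hF=F(v,y+h)-F(v,y)$. For $r\in\{2,\infty\}$, let $[F]_r^2$ be the
supremum over unit discs of
\[
\int_{|h|\le1}\|\Delta_hF\|_{L^2_yL^r_v}^2\,|h|^{-3}\,dh .
\]
By \eqref{lapse}, $\|\Delta_ha\|_{L^4_y}\les\ep|h|^{3/4}$. By Sobolev's
inequality, $\|\chi\|_{L^2_vL^4_y}\les\ep+[\chi]_2$. Thus
\[
\|\chi\,\Delta_ha\|_{L^2_yL^2_v}\les\ep|h|^{3/4}(\ep+[\chi]_2).
\]
Take differences in the transport equations $\pr_v\tr\chi=-a|\chi|^2$ and
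$\pr_vJ=a\chi J$. In the first one, estimate one factor of $\chi$ by
\eqref{ray}. This gives
\begin{equation}\label{diff}
[\tr\chi]_\infty\les\ep+\ep[\chi]_2,\qquad[J]_\infty\les\ep+[\chi]_2 .
\end{equation}

The matrix $(\chi J)_{Ba}=\g(\D_aL,e_B)$ is a block of $A$. The second equation
in \eqref{struct} also holds in the coordinates $(v,y)$. Since $p$ is bounded,
it shows that the curl of $\chi J$ is $O(\ep)$ in
$L^{4/3}_yL^2_v\subset L^2_vH^{-1/2}_y$. Write
\[
\chi J=\hat\chi+\mathcal Y,\qquad
\mathcal Y=\tfrac12\tr\chi\,I+\chi(J-I),
\]
where $\hat\chi$ is the trace-free part of $\chi$. By \eqref{ray} and
\eqref{diff},
\[
[\mathcal Y]_2\les[\tr\chi]_\infty+\ep[\chi]_2+\ep[J]_\infty
\les\ep+\ep[\chi]_2 .
\]
On symmetric trace-free matrices, the curl is the Cauchy--Riemann operator. Its
interior $H^{1/2}$ estimate yields $[\hat\chi]_2\les\ep+\ep[\chi]_2$. Hence
$[\chi]_2\les\ep$, and \eqref{diff} gives $[\tr\chi]_\infty\les\ep$. This
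completes the proof of (W3).
\end{proof}

\subsection{Spacelike faces}\label{secspace}
Assume \eqref{dataII}. Let $S'$ be $\pr\Si$ or a coordinate sphere in the
interior of $\Si$. Extend $g$ across $\pr\Si$ as an $H^2$ metric, and mollify
it at scale $\la$ to obtain $g_\la$. Multiply all metrics by $\la^{-2}$. In
rescaled coordinates, the derivatives of $g_\la$ are $O(\la^{1/2})$, and
\[
\|g-g_\la\|_{H^2_\ul}+\|k\|_{H^1_\ul}\les\la^{1/2}.
\]
The constants depend on $\Lambda$, $\ga_0$ and the radius of $S'$. The metric
$\ga=g_\la|_{S'}$ is $C\la^{1/4}$-flat. In the Fermi coordinates $(r,y)$ of
$g_\la$ about $S'$, we have $g=dr^2+\ga+O(\la^{1/2})$ in $H^2_\ul$ for
$|r|\le2$.

Let $u$ be the $g$-unit normal of the level sets of $r$, pointing towards
increasing $r$. The tangential derivatives of $T$ and $u$ are $O(\la^{1/2})$ in
$H^1_\ul$. Hence they are $O(\la^{1/2})$ in $H^{1/2}_\ul$ on each level set. By
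the Gauss and Codazzi equations, $\|\R\|_{L^2_\ul}\les\la^{1/2}$. So
(W1)--(W3) hold with $\ep=C\la^{1/4}$ and $m_i=n_i$, for the following choices.
\begin{itemize}
\item If $S'$ is interior, take $v=|r|$ and $(n_0,n_1)=(T,u)$. This is a flat
wedge.
\item If $S'=\pr\Si$ and $r$ increases inwards, take $v=r/\sqrt3$,
$n_0=(2T-u)/\sqrt3$ and $n_1=(T-2u)/\sqrt3$. This is a face with
$\ell_-=(1,-2)$.
\end{itemize}

\subsection{Conclusion of the proof of Theorem~\ref{main}}
On each null hypersurface, Raychaudhuri's equation reads
\[
\pr_s\tr\chi=-|\chi|^2\le-\tfrac12(\tr\chi)^2 .
\]
Since $\tr\chi$ is finite up to $s=1$, it satisfies $\tr\chi\ge-2/(1-s)$. It is
also non-increasing. Hence, on every generator,
\begin{equation}\label{focus}
-4\le\tr\chi\le\Lambda\quad\text{for }s\le\tfrac12,\qquad
\int_0^{1/2}|\chi|^2\,ds\le\Lambda+4 .
\end{equation}
Rescale $\g\to\la^{-2}\g$ and $s\to s/\la$. For small $\la$, \eqref{focus}
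gives \eqref{ray} with $\ep=C\la^{1/2}$, and the flux becomes $O(\la)$.

In case (I), let $\ga$ be $\la^{-2}$ times the mollification of $\gd$ at scale
$\la$. It is $C\la^{1/4}$-flat. By \eqref{dataI}, the norms on $S_0$ in
Proposition~\ref{null} are $O(\la^{1/2})$. Apply the proposition to $\HH_+$ and
$\HH_-$. The two pairs $(n_0,n_1)$ agree on $S$, so we obtain a
$C\la^{1/4}$-wedge. Fix $\la=\la(\Lambda,\ga_0)$ such that
Theorem~\ref{small} applies. Every footprint meets $S$, so a footprint of small
diameter lies in $N_{1/2}$. Both assertions of Theorem~\ref{main} follow.

In case (II), take $\ga$ and the face $N_-$ from Section~\ref{secspace} with
$S'=\pr\Si$. On $S$ we have $n_0+n_1=\sqrt3\,L$, and we apply
Proposition~\ref{null} with this generator. The hypotheses on $S_0$ follow from
the trace theorem. The flux changes by a universal factor.
Theorem~\ref{small} now gives the second assertion. It also gives the first for
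footprints in a neighbourhood of $S$ whose size depends only on $\Lambda$ and
$\ga_0$. This covers all small footprints that meet $\HH$.

Through every remaining point of $\Si$ passes an interior coordinate sphere of
controlled radius. At a smaller scale, again depending only on $\Lambda$ and
$\ga_0$, this sphere carries a flat $\ep_0$-wedge. The sets $N_{1/2}$ of
finitely many such wedges contain all remaining footprints of small diameter.
Apply Theorem~\ref{small} to them in the development of the interior of $\Si$,
whose future half is contained in $\MM$. This proves Theorem~\ref{main}. \qed

\appendix
\section{Proof of Proposition~\ref{ext}}\label{appext}

By \cite{Cz1} and scaling, it suffices to extend the data to a ball
$B_R\supset\Omega$. We use right inverses of the linearised constraints that
preserve vanishing on $\Omega$. Operators with such support properties are
developed in \cite{MOT,IMOT}. The algebra below is an instance of the
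Bernstein--Gelfand--Gelfand construction, see \cite{CH}.

On $3$-forms, $\KK$ is a right inverse of the divergence. For a matrix field
$W$, put $(\Div W)_i=\pr_jW_{ij}$ and $\mathsf a(W)_l=\epsilon_{lij}W_{ij}$,
and define
\[
(\mathsf CW)_{ij}=\epsilon_{jab}\,\pr_a\big(\tfrac12\tr W\,\de_{ib}-W_{bi}\big).
\]
Direct computation gives
\[
\Div\mathsf CW=0,\qquad\mathsf a(\mathsf CW)=\Div W,\qquad
\tr\mathsf CW=-\Div\mathsf a(W).
\]
Let $\mathsf S_1$ be $\KK$ applied row by row. Define
\[
\mathsf S_2=\mathsf S_1-\mathsf C\,\mathsf S_1\mathsf a\,\mathsf S_1,\qquad
\mathsf S_3X=\mathsf S_2X+\mathsf C\big(W_0-\mathsf S_2\Div W_0\big),
\]
where $W_0$ is the antisymmetric matrix with
$\mathsf a(W_0)=\KK\tr\mathsf S_2X$. Both operators are right inverses of the
divergence, and both gain one derivative. The values of $\mathsf S_2$ are
symmetric, and those of $\mathsf S_3$ are symmetric and trace-free. For a
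scalar $F_0$, put $\pi=\mathsf S_2\KK F_0$. Then $h=\pi-\frac12(\tr\pi)e$
solves $\pr_i\pr_jh_{ij}-\triangle\tr h=F_0$.

Parametrise maximal data by pairs $\mathsf u=(h,\kappa)$ of symmetric tensors,
with $g=e+h$ and $k=\kappa-\frac13(\tr_g\kappa)g$. The constraint map is
\[
\big(R_g-|k|^2,\ \Div_gk\big)=\Phi\mathsf u+\mathcal Q(\mathsf u).
\]
Here $\Phi$ is linear. The map $\mathcal Q:H^2\times H^1\to L^2$ is smooth near
$0$ and vanishes there to second order. We have just constructed a right
inverse $\mathsf S:L^2\to H^2\times H^1$ of $\Phi$ on $B_{3R}$. If $F$ vanishes
on $\Omega$, then so does $\mathsf SF$.

Let $\mathsf u_0$ be the Stein extension of the given data. It is smooth and
has size $O(\de)$. Let $\psi$ be a cut-off equal to $1$ on $B_R$ and supported
in $B_{2R}$. The equation
\[
F=-\psi\big(\Phi\mathsf u_0+\mathcal Q(\mathsf u_0+\mathsf SF)\big)
\]
is a contraction on a ball of radius $O(\de)$ in $L^2$. The iterates starting
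from $0$ vanish on $\Omega$, because $\mathsf u_0$ solves the constraints
there. So $\mathsf u_0+\mathsf SF$ extends the data and solves the constraints
on $B_R$.

A small translate of $F$ solves the same equation with $\psi$, $\mathsf u_0$
and the weight of $\KK$ translated. These depend smoothly on the translation.
By the implicit function theorem, so does the translate of $F$, as an element
of $L^2$. Hence $F$ is smooth. \qed

\section{Proof of Lemma~\ref{coords}}\label{appcoords}

We drop the tildes and treat $t\ge0$. Consider an orthonormal frame of the
slices. Let $\theta^i$ be its coframe, annihilating $T$, and let $\omega$ be the
matrix of the projected connection. Then
\begin{equation}\label{cartan}
|d\theta|\les|\omega|+|\D T|,\qquad|d\omega|\les|\R|+|\D T|^2+|\omega|^2 .
\end{equation}
On $0\le t\le t_1$ we consider pairs consisting of such a frame and of a map
$z$ to $\RRR^3$ that is bi-Lipschitz and onto on each slice. Both are Lipschitz
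and piecewise smooth in $t$. At $t=0$ they are the given coordinates and their
Gram--Schmidt frame. The \emph{size} of the pair is
\[
\|\theta-dz\|_{L^\infty}+\sup_t\|\omega\|_{L^4_\ul},
\]
where $\ul$ refers to unit balls in $z$. We show that a pair of size at most
$\de^{1/2}$ can be replaced by one of size $O(\de)$.

Work in the coordinates $(t,z)$. Let $\Pi$ be convolution in $z$ with a bump
function of integral one. Cartan's formula for the Lie derivative gives
$1-\Pi=d\mathsf K+\mathsf Kd$ on spacetime forms. Here $\mathsf K$ is a
convolution in $z$ with a compactly supported kernel of size $O(|z|^{-2})$. It
maps $L^2_\ul$ to $L^4_\ul$, and $L^4_\ul$ to $L^\infty$. For a $1$-form $c$,
put
\[
\psi_c=\mathsf Kc-(\mathsf Kc)|_0+\int_0^t(\Pi c)(\pr_t)\,dt',
\]
where $|_0$ denotes the pull-back to $t=0$, extended independently of $t$. Then
$\psi_c$ vanishes at $t=0$, and
\begin{equation}\label{hom}
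c-d\psi_c=c|_0+\mathsf Kdc-(\mathsf Kdc)|_0+\int_0^t\iota_{\pr_t}\Pi\,dc\;dt' .
\end{equation}

First take $c=\omega$. By \eqref{cartan} and \eqref{KRSest}, $d\omega=O(\de)$
in $L^\infty_tL^2_\ul$. So $\psi_\omega=O(\de^{1/2})$ in $L^\infty$, and
\eqref{hom} gives $\omega-d\psi_\omega=O(\de)$ in $L^\infty_tL^4_\ul$. Rotate
the frame by $e^{-\psi_\omega}$. The new connection matrix is $O(\de)$ in
$L^\infty_tL^4_\ul$, and so is $d\theta$. We still have
$\theta-dz=O(\de^{1/2})$.

Next take $c=\theta^i-dz^i$, and replace $z^i$ by $z^i+\psi_c$. This is a
perturbation with small Lipschitz constant. By \eqref{hom}, the new pair has
size $O(\de)$.

Finally, extend the pair beyond $t_1$. Keep $z$ constant along the flow of $T$,
and transport the frame by the projected connection. As $\R$ and $\D T$ are
bounded, the size stays below $\de^{1/2}$ for a time independent of $t_1$.
Starting from $t_1=0$, we reach $t=3$ in finitely many steps. Since
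$\g=-n^2dt^2+\sum_i\theta^i\otimes\theta^i$, the lemma follows. \qed

\end{document}
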